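\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Rig}{\mathrm{Rig}}
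\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\bir}{\mathrm{bir}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Tilting and specialization of birational types]{Tilting of rigid varieties and specialization of birational types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Grothendieck ring of smooth quasi-compact rigid varieties over a perfectoid field is isomorphic to the one over its tilt. As a consequence, birational types, rationality, stable rationality and classes in the Grothendieck ring of varieties specialize from characteristic zero to characteristic $p$, in every dimension and for every $p$, provided that desingularization and weak factorization hold for varieties over the residue field. Nothing is assumed about schemes of mixed characteristic.
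\end{abstract}

\maketitle

\section{Introduction}

Let $\cO$ be a complete discrete valuation ring whose residue field $k$ is perfect, and let $F$ be its fraction field. Several invariants of a smooth proper $F$-variety are read off from the special fiber of a model. One is the motivic Serre invariant of Loeser and Sebag \cite{LS}, which lies in $K_0(\Var_k)/(\LL-1)$. Yasuda \cite{Yas} refined it to an element of $K_0(\Var_k)_{\QQ}/(\LL-1)^2$, assuming desingularization and weak factorization for $\cO$-schemes. When $k$ has characteristic zero, these two tools are available, and they yield an invariant in $K_0(\Var_k)$ itself, the motivic volume (see also \cite{HK}). Using it and its birational variant, Nicaise and Shinder \cite{NS} and Kontsevich and Tschinkel \cite{KT} proved that stable birational types and birational types specialize. For reduction modulo $p$, the classical results concern weaker properties, such as ruledness \cite{Mat} and universal triviality of $\mathrm{CH}_0$ \cite{CTP}.

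In this paper we move such questions from mixed characteristic to characteristic $p$. We do so for the universal additive invariant.

\begin{defn}
For a complete non-archimedean field $L$, let $K_0(\Rig_L)_n$ be the abelian group generated by the isomorphism classes of smooth, quasi-compact, separated rigid $L$-varieties of pure dimension $n$, with the relations
\[
[\emptyset]=0,\qquad [U\cup V]+[U\cap V]=[U]+[V]
\]
for quasi-compact open subsets $U,V$ of such a variety. Products make $K_0(\Rig_L):=\bigoplus_nK_0(\Rig_L)_n$ a graded ring.
\end{defn}

Nothing is inverted here, and a variety is not identified with its purely inseparable covers. Our main result holds without any assumption:

\begin{thm}\label{thm:main}
Let $K$ be a perfectoid field of characteristic zero and let $K^\flat$ be its tilt. There is a canonical isomorphism of graded rings
\[
\mu\colon K_0(\Rig_K)\xrightarrow{\ \sim\ }K_0(\Rig_{K^\flat}).
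\]
\end{thm}

The map $\mu$ is characterized in Proposition \ref{prop:main}. For the application we need the analogues over $k$ of the theorems of Hironaka and of Abramovich, Karu, Matsuki and W\l odarczyk \cite{AKMW}.

\begin{assumption}\label{assu}
Let $Y$ be a reduced separated $k$-scheme of finite type and let $U\subset Y$ be a smooth dense open subset.
\begin{enumerate}
\item (Desingularization) There is a blowup $Y'\to Y$ with center disjoint from $U$ such that $Y'$ is smooth and $Y'\setminus U$ is a simple normal crossing (snc) divisor.
\item (Weak factorization) Any two such blowups are connected by a finite chain of smooth $k$-schemes, proper over $Y$ and containing $U$ as the complement of an snc divisor. Of two consecutive members, one is the blowup of the other along a smooth center which lies in this divisor and has normal crossings with it.
\end{enumerate}
\end{assumption}

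A recently released anonymous Lean project is reported in \cite{JS} to prove resolution of singularities in every positive characteristic. According to \cite{Zha}, its statements include principalization and weak factorization over perfect fields. The author has not compared the formal statements with Assumption \ref{assu}, so we keep the latter as a hypothesis.

Let $\pi$ be a uniformizer of $\cO$. An $\cO$-scheme $\cX$ is \emph{strictly semistable} of relative dimension $n$ if it is Zariski locally \'etale over
\[
\cM_j:=\Spec\cO[x_0,\dots,x_n]/(x_0\cdots x_j-\pi)
\]
for some $j\le n$. For a nonempty set $H$ of irreducible components of $\cX_k$, let $D_H^\circ$ be the set of points lying on the members of $H$ and on no other component. Put
\[
\psi(\cX):=\sum_H[D_H^\circ](1-\LL)^{|H|-1},\qquad
\psi_{\bir}(\cX):=\sum_H(-1)^{|H|-1}\{D_H^\circ\times\PP^{|H|-1}\}.
\]
The first lies in $K_0(\Var_k)$. The second lies in the free abelian group on birational types over $k$, where $\{Y\}$ is the sum of the types of the components of $Y$.

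\begin{thm}\label{thm:spec}
Suppose that $F$ has characteristic zero, that $k$ has characteristic $p$, and that Assumption \ref{assu} holds. Let $\cX$ be proper and strictly semistable over $\cO$. Then $\psi(\cX)$ depends only on the class of $\cX_F$ in $K_0(\Var_F)$, and $\psi_{\bir}(\cX)$ depends only on the birational type of $\cX_F$.
\end{thm}

Applying this to smooth schemes, to projective spaces and to their products, we get:

\begin{cor}
Under the same hypotheses, let $\cX$ and $\cY$ be connected smooth proper $\cO$-schemes. If $\cX_F$ and $\cY_F$ are birational (resp.\ stably birational), then so are $\cX_k$ and $\cY_k$. In particular, if $\cX_F$ is rational (resp.\ stably rational), then so is $\cX_k$.
\end{cor}

The closest predecessors of Theorem \ref{thm:main} are Scholze's tilting equivalence \cite{Sch1} and Vezzani's equivalence of rigid motives with rational coefficients \cite{Vez}. Neither distinguishes a variety from its purely inseparable covers, which we must do in order to see rationality.

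Our proof uses an idea going back to Krasner and Deligne \cite{Del}: what is determined modulo $p$ can be carried to characteristic $p$. We apply it to \emph{charts}, that is, varieties on which a ball of radius close to one acts by translations. The difficulty is that two charts of very different shapes may meet in a set that is not determined modulo $p$ in either of them. We overcome it by induction on the \emph{depth} of points, which is essentially Temkin's K\"ahler seminorm \cite{Tem}. We also use Berkovich's device of moving a point to the generic point of its orbit \cite{Ber}, and variants of Tate's normalized traces.

\section{Preparatory reductions}

\begin{notation}
Let $L$ be one of the fields $K$ and $K^\flat$, and let $L^*$ be the other. Let $C$ and $C^*$ be completed algebraic closures corresponding under tilting. We use the additive valuation $v$ with $v(p)=1$ on $K$ and $v(a)=v(a^\sharp)$ on $K^\flat$. The common value group $\Gamma$ is dense in $\RR$. Modulo elements with $v\ge1$, the rings $\cO_C$ and $\cO_{C^*}$ are identified. For a tuple or a matrix, $v$ is the minimum over the entries.

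Rigid varieties are viewed as adic spaces. They are smooth, quasi-compact, separated and of pure dimension $n$. For a function $f$ and a point $w$, we write $v(f(w))$ for the real valuation at the rank one generization of $w$, and $v(f)$ for its infimum over $w$. A strict inequality for $v(f(w))$ persists in a neighborhood of $w$.

Let $\cF(X)$ be the group of integer-valued constructible functions on $X$. It is generated by the indicator functions of quasi-compact opens, and its elements are determined by their values on $X(C)$. By inclusion-exclusion, each $\phi\in\cF(X)$ has a class $[\phi]\in K_0(\Rig_L)_n$. We put $\supp\phi:=\{\phi\ne0\}$.
\end{notation}

For $0\le r\in\Gamma$, let $B(r)$ be the $n$-dimensional polydisc $\{v(h)\ge r\}$, and let $\BB:=B(0)$. A \emph{framing} of $U$ is an \'etale morphism $y\colon U\to\BB$. It defines Hasse derivatives $\partial^{[\nu]}$ for $\nu\in\ZZ_{\ge0}^n$.

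\begin{defn}
A framed variety $(U,y)$ is a \emph{chart of level $r$} if there is a morphism $U\times B(r)\to U$, $(P,h)\mapsto P+h$, such that $P+0=P$ and $y(P+h)=y(P)+h$.
\end{defn}

A lift along $y$ of a map from a connected space is determined by its value at one point. Hence this morphism is unique and is a group action. The saturation of a quasi-compact open subset under the action is quasi-compact and open, since the action morphism is smooth. For $w\in U$, let $\rho(w)$ be the image of the Gauss point of $\{w\}\times B(r)$. An invariant $\phi\in\cF(U)$ satisfies $\phi\circ\rho=\phi$.

Suppose that $U$ is affinoid, and take $c\in L$ with $v(c)=r$. For $f\in\cO(U)$ we have
\[
f(P+h)=\sum_\nu f_\nu(P)(h/c)^\nu,\qquad f_\nu:=c^{|\nu|}\partial^{[\nu]}f.
\]
We call the $f_\nu$ the \emph{Taylor coefficients} of $f$. They tend to zero, and
\[
v(f_\nu)\ge v(f),\qquad |f(\rho(w))|=\max_\nu|f_\nu(w)|.
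\]
It follows that $\rho^{-1}$ of a rational subset is an invariant quasi-compact open subset. So every invariant constructible function is a linear combination of indicator functions of such subsets.

\begin{lem}\label{lem:thicken}
Let $(W,y)$ be a framed affinoid.
\begin{enumerate}
\item It is a chart of level $s$ for all large $s\in\Gamma$.
\item Let $0\le r<r'$ with $r'\in\Gamma$. There is a rational subdomain $S\subset W$ which is a chart of level $r'$ and contains every point $w$ such that $v(\partial^{[\nu]}f(w))\ge-r|\nu|$ for all $\nu$ and all power-bounded $f$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Prop.\ 1.7.1]{Hub}, we have $\cO(W)=L\langle y,\xi_1,\dots,\xi_m\rangle/(g_1,\dots,g_m)$ with $\Delta:=\det(\partial g/\partial\xi)$ invertible. On the ambient polydisc, $v(\Delta)$ is then bounded wherever $v(g)$ is large. By Hensel's lemma, every sufficiently good approximate solution of $g=0$ can be corrected, uniformly, to a solution with the same $y$. Applying this to $(y+h,\xi)$ gives (1).

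For (2), choose $r_1\in\Gamma$ with $r<r_1<r'$. Let $S_N\subset W$ be defined by $v(\partial^{[\nu]}\xi)\ge-r_1|\nu|$ for $1\le|\nu|\le N$. Substitute $y+h$ and the Taylor polynomial of $\xi$ of order $N$ into $g$. The result is power-bounded on $S_N\times B(r_1)$ and has no terms of degree $\le N$ in $h$. So it has $v\ge N(r'-r_1)$ on $S_N\times B(r')$. For large $N$, Hensel's lemma gives a lift $S_N\times B(r')\to W$ of the translation.

Let $S$ be the set of $P\in S_N$ with $P+B(r')\subset S_N$. It is invariant under $B(r')$, and is defined by
\[
v(\partial^{[\nu']}\partial^{[\nu]}\xi)\ge-r_1|\nu|-r'|\nu'|\qquad(1\le|\nu|\le N).
\]
All but finitely many of these inequalities hold throughout $S_N$, and all hold strictly at the points $w$ in question.
\end{proof}

\begin{lem}\label{lem:cover}
Let $U$ be a chart of level $r$ and let $r<r'\in\Gamma$. Then $U$ is a finite union of $B(r')$-invariant affinoid opens.
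\end{lem}

\begin{proof}
Let $w\in U$. The operator $\partial^{[\nu]}$ lowers the Gauss valuation of $B(r)$ by at most $r|\nu|$. So Lemma \ref{lem:thicken}, applied to an affinoid neighborhood of $\rho(w)$, gives a $B(r')$-invariant affinoid $S\ni\rho(w)$.

Lift $w$ to $\tilde w\in U_C$. The preimage of $S$ in $\{\tilde w\}\times B(r)$ is a neighborhood of the Gauss point. Hence $\tilde w+g\in S_C$ for all $g\in B(r)(C)$ whose reduction avoids a certain hypersurface. Choose $g$ over a finite Galois extension of $L$ so that all its conjugates $g'$ have this property. Then $\bigcap_{g'}(S-g')$ is a Galois-stable affinoid. It descends to a $B(r')$-invariant affinoid open containing $w$.
\end{proof}

We next tilt charts, using the language of \cite{Sch2}. For $0<r\le1$, the quotient v-sheaf $Q_r:=\BB^\diamond/B(r)^\diamond$ is the $n$th power of $\cO^+$ modulo an element of valuation $r$. It is therefore the same for $L$ and $L^*$. A rigid variety and its diamond have the same \'etale site \cite[Lem.\ 15.6]{Sch2}, and separated \'etale morphisms satisfy v-descent \cite[Prop.\ 9.7]{Sch2}. The action on a chart is a descent datum along $\BB^\diamond\to Q_r$. Thus charts of level $r$, over either field, are equivalent to quasi-compact separated \'etale morphisms to $Q_r$. We obtain mutually inverse equivalences $U\mapsto U^*$ between charts over $L$ and over $L^*$, where
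\begin{equation}\label{eq:star}
(U^*)^\diamond=(U^\diamond/B(r)^\diamond)\times_{Q_r}\BB_{L^*}^\diamond.
\end{equation}
They are compatible with increasing $r$ and with products, and they match invariant quasi-compact opens.

Concretely, let $U$ be a chart over $K$, and let $U_\infty$ be the perfectoid space obtained by adjoining all $p$-power roots of the coordinates $y_i$. Then the tilt of $U_\infty$ is the perfection of $U^*$. Indeed, $U^*$ is the pullback of $U$ by $\sharp\colon\BB_{K^\flat}^\diamond\to\BB_K^\diamond$, which is a map over $Q_r$.

We say that $P\in U(C)$ and $P^*\in U^*(C^*)$ \emph{correspond} if they have the same image in the common quotient by $B(1)$. This matches $B(1)$-orbits bijectively. If $P$ and $P^*$ correspond and $h\equiv h^*$ modulo $v\ge1$, then so do $P+h$ and $P^*+h^*$.

Theorem \ref{thm:main} is reduced to:

\begin{prop}\label{prop:main}
For every $n$, the following hold.
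\begin{enumerate}
\item For each $0<r\in\Gamma$, the charts of level $r$ generate $K_0(\Rig_L)_n$.
\item There are $r_n>0$ and a homomorphism $\mu\colon K_0(\Rig_L)_n\to K_0(\Rig_{L^*})_n$ such that $\mu[U]=[U^*]$ for all charts $U$ of level $<r_n$.
\end{enumerate}
\end{prop}

Indeed, by (1), the maps $\mu$ for $L=K$ and $L=K^\flat$ are unique, multiplicative and inverse to each other. For $n=0$ the proposition is the tilting equivalence for finite \'etale algebras. We suppose $n\ge1$ and prove it in the next four sections. We fix $\eps,\delta\in\Gamma$ with
\[
0<2\delta<\eps\le\frac1{100np}.
\]

\section{An estimate for derivatives}

Let $X$ be a connected framed affinoid, and let $w\in X$ be a point at which no nonzero function vanishes. In this section $v$ denotes the real valuation which $w$ defines on the fraction field $\kappa$ of $\cO(X)$, and $E$ is the completion of $\kappa$. Put $I_m:=(p^{-m}\ZZ\cap[0,1))^n$.

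\begin{lem}\label{lem:estimate}
Let $y\in\cO(X)^n$ satisfy $v(y)\ge0$ and $dy_1\wedge\dots\wedge dy_n\ne0$. Suppose that $v(\partial f/\partial y_i)\ge v(f)-\eta$ for all $f\in\kappa$ and all $i$, where $0<c:=np\eta\le1/4$.
\begin{enumerate}
\item If $L=K$, then for all $m$ and all $g_\alpha\in E$, we have
\[
v\Big(\sum_{\alpha\in I_m}g_\alpha y^\alpha\Big)\le\min_\alpha v(g_\alpha)+n\eta
\]
in an algebraic closure of $E$.
\item The Hasse derivatives with respect to $y$ satisfy $v(\partial^{[\nu]}f)\ge v(f)-2c|\nu|$ for all $f\in\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ range over $\{0,\dots,p-1\}^n$. We first show that
\begin{equation}\label{eq:pbasis}
v\Big(\sum_\gamma g_\gamma^py^\gamma\Big)\le pl+n(p-1)\eta,\qquad l:=\min_\gamma v(g_\gamma).
\end{equation}
Take $\gamma_0$ maximal among the indices with $v(g_\gamma)=l$, and apply $\partial^{\gamma_0}/\gamma_0!$ to the sum. The terms in which some $g_\gamma^p$ is differentiated have $v\ge pl+1-n(p-1)\eta>pl$. Among the others, only $g_{\gamma_0}^p$ has valuation $pl$, and the rest have larger valuation. So the result has valuation $pl$, which proves (\ref{eq:pbasis}).

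We prove (1) by induction on $m$. Put $g=\sum g_\alpha y^\alpha$ and $l=\min v(g_\alpha)$. Modulo $v\ge pl+1$,
\begin{equation}\label{eq:power}
g^p\equiv\sum_{\beta\in I_{m-1}}s_\beta y^\beta,\qquad s_\beta:=\sum_\gamma g_{(\beta+\gamma)/p}^py^\gamma.
\end{equation}
By induction and (\ref{eq:pbasis}), the right side has $v\le pl+c<pl+1$. Hence $pv(g)\le pl+c$.

For (2), we claim that every $f$ is a sum of terms $g^py^\gamma$ with $pv(g)\ge v(f)-c$. In characteristic $p$ this follows from (\ref{eq:pbasis}), since $y$ is a $p$-basis of $\kappa$. In characteristic zero the sum is a convergent series in $E$, obtained as follows. The completion of $E(y^{1/p^\infty})$ is finite over a completed residue field of the perfectoid polydisc, so it is perfectoid \cite[Th.\ 3.7, Cor.\ 6.7]{Sch1}. After scaling $f$ by a $p$th power, we may assume $0\le v(f)\le1/2$. We can then find $g=\sum_{\alpha\in I_m}g_\alpha y^\alpha$ with $v(f-g^p)\ge1$. By (1), $pv(g_\alpha)\ge v(f)-c$. By (\ref{eq:power}) and (1) again, $v(f-s_0)\ge v(f)+1/4$. Repeating this with $f-s_0$ proves the claim.

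Let $b_j$ be the least number such that $v(\partial^{[\nu]}f)\ge v(f)-b_j$ for all $f$ and all $|\nu|=j$. We show $b_j\le2cj-c$ by induction on $j\ge1$. For $0<|\nu|\le j$, we have
\[
\partial^{[\nu]}(g^p)=(\partial^{[\nu/p]}g)^p+pR,
\]
where the first term is absent unless $p\mid\nu$, and $R$ is an integral combination of products $\prod_{i=1}^p\partial^{[\nu_i]}g$ with $\sum\nu_i=\nu$. By induction, the first term has $v\ge pv(g)-2cj+2c$, and so does $g^p$ itself. In characteristic $p$, the claim and the Leibniz rule finish the proof. In characteristic zero, $b_j$ is finite because $\partial^{[\nu]}=\partial^\nu/\nu!$, and $v(R)\ge pv(g)-\max(2cj,b_j)$. We get
\[
b_j\le\max(2cj-c,\ 2cj+c-1,\ b_j+c-1),
\]
and so $b_j\le2cj-c$.
\end{proof}

\section{The case of two framings}

Let $(W,y)$ be a framed affinoid and let $r<1$. We say that $\phi\in\cF(W)$ \emph{has level $r$ for $y$} if, for every $C$-point $P$ of its support, the map $h\mapsto y(P)+h$ lifts to a map $B(r)_C\to W_C$ through $P$ along which $\phi$ is constant. By Lemma \ref{lem:thicken}, $\phi$ is then an invariant function on an affinoid chart $S\subset W$ of any given level in $(r,1]\cap\Gamma$. So it defines $\phi^*\in\cF(S^*)$, taking the same values at corresponding points. The class
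\[
\tau_y(\phi):=[\phi^*]\in K_0(\Rig_{L^*})_n
\]
is additive in $\phi$. It does not depend on $S$, as we can intersect two choices. We will show that it does not depend on $y$ either.

\begin{lem}\label{lem:function}
Let $U$ be a chart of level $\eps$ over $K$.
\begin{enumerate}
\item If $U^*$ is affinoid, then for $z\in\cO^+(U)$ there is $f\in\cO^+(U^*)$ with $v(f^\sharp-z)>1/3$ on $U_\infty$.
\item If $U$ is affinoid, then for $z\in\cO^+(U^*)$ there is $f\in\cO^+(U)$ with $v(f-z^\sharp)>1/3$ on $U_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $U_\infty$ is affinoid perfectoid, there are $q=p^m$ and $g\in\cO^+(U^*)$ with $(g^{1/q})^\sharp\equiv z$ modulo $p$. Translation by $B(1)$ changes $z$ by elements with $v\ge1-\eps$, so it changes $g$ by elements with $v\ge q(1-\eps)$. Therefore
\[
v(\partial_i^{[p^j]}g)\ge q(1-\eps)-p^j\ge q(1/2-\eps)\qquad(j<m).
\]
Let $\nu\ne0$ have all entries $<q$. By Lucas' theorem, $\partial^{[\nu]}$ is a unit times $\partial^{[\nu']}\partial_i^{[p^j]}$ for some $i$, $j<m$ and $\nu'$. Since $\partial^{[\nu']}$ lowers $v$ by at most $nq\eps$, we get $v(\partial^{[\nu]}g)>q/3$. Now the $y^\nu$ with entries $<q$ form a basis of $\cO(U^*)$ over its subring of $q$th powers, and $\sum_\nu(-y)^\nu\partial^{[\nu]}$ is the projection to that subring. We take for $f$ the $q$th root of the projection of $g$.

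(2) We have $\cO(U_\infty)=\cO(U)\,\hat\otimes_{K\langle y\rangle}K\langle y^{1/p^\infty}\rangle$; this is true locally on $U$, and hence globally by Tate acyclicity. Approximate $z^\sharp$ modulo $v\ge2$ by $\sum_{\alpha\in I_m}f_\alpha y^\alpha$ with $f_\alpha\in\cO(U)$. Extend the base to a completed algebraic closure, and choose a compatible system $\zeta$ of primitive $p$-power roots of unity. Let $\gamma_i$ multiply the roots of $y_i$ by $\zeta$. On $U^*$ it is the translation by $(\zeta-1)y_i$ in the $i$th coordinate, and $v(\zeta-1)=p/(p-1)$ in the tilt. So $v(\gamma_iz-z)\ge p/(p-1)-\eps$. Taking $p$th roots, applying $\sharp$ and raising to the $p$th power, we get the same bound for $\gamma_iz^\sharp-z^\sharp$.

Shilov points are fixed by $\rho$, so Lemma \ref{lem:estimate}(1) applies to them with $\eta=\eps$. If $\alpha_i\ne0$, then $\gamma_i-1$ multiplies $y^\alpha$ by a constant with $v\le1/(p-1)$. Thus $v(f_\alpha)\ge1-(n+1)\eps$ for $\alpha\ne0$, and we take $f=f_0$.
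\end{proof}

\begin{prop}\label{prop:two}
Let $y$ and $z$ be framings of an affinoid $W$. If $\phi\in\cF(W)$ has level $r<\eps$ for both, then $\tau_y(\phi)=\tau_z(\phi)$.
\end{prop}

\begin{proof}
Applying Lemma \ref{lem:thicken} twice, we find affinoids $\supp\phi\subset S\subset T\subset W$ such that $(T,z)$ and $(S,y)$ are charts of level $<\eps$. Write $+_z$ and $+_y$ for the two actions. Each framing is power-bounded on the orbits of the other. So uniqueness of lifts gives, for $Q\in S(C)$ and $l\ge2\eps$,
\begin{equation}\label{eq:balls}
Q+_zB(l)\subset Q+_yB(l-\eps),\qquad Q+_yB(l)\subset Q+_zB(l-\eps).
\end{equation}
Fix $\lambda\in\Gamma$ between $1/4$ and $1/3$. By Lemma \ref{lem:cover}, $S^*$ is covered by $B(\eps)$-invariant affinoids. Cutting $\phi$ accordingly, we may assume that $\phi^*$ is supported in one of them, say $V$. The pieces of $\phi$ are invariant under $+_yB(\eps)$, and hence under $+_zB(\lambda)$, which is all we use below.

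By Lemma \ref{lem:function}, there is $f\colon V\to\BB$ congruent to $z$ modulo $v\ge\lambda$. Together with the map
\[
V^\diamond\to S^\diamond/B(1)^\diamond\to T^\diamond/B(\lambda)^\diamond
\]
given by (\ref{eq:balls}), it defines by (\ref{eq:star}) a map $\Phi\colon V\to T^*$ over $f$. This is a morphism of rigid varieties, since $T^*$ is \'etale over $\BB$. A point of $T^*(C^*)$ is a pair $(Q+_zB(\lambda),\,z^*)$ with $z^*\equiv z(Q)$ modulo $v\ge\lambda$. If $P\in V(C^*)$ corresponds to $Q\in S(C)$, then
\[
\Phi(P)=(Q+_zB(\lambda),\,f(P)).
\]
Thus $\Phi$ pulls back the function defined by $\phi$ on $T^*$ to the one on $V$. It suffices to show that $\Phi$ is an open immersion whose image contains the support.

Let $P$ and $Q$ correspond, and let $v(h)=1/10$. The nonlinear terms of $z(Q+_yh)-z(Q)$ have $v\ge1/5-2\eps$, and $v(\partial y/\partial z)\ge-\eps$. So this difference has $v\le1/10+\eps$. The same bound then holds for $f(P+h^*)-f(P)$, and for its linear part, whenever $v(h^*)=1/10$. Hence the Jacobian matrix of $f$ at $P$ has an inverse with $v\ge-\eps$. In particular $\Phi$ is \'etale. By Hensel's lemma, $f$ maps $P+B(\lambda-\eps)$ injectively onto a set containing $f(P)+B(\lambda)$.

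If $\Phi(P_1)=\Phi(P)$, then $P_1\in P+B(\lambda-\eps)$ by (\ref{eq:balls}), and so $P_1=P$. Being \'etale and injective on $C^*$-points, $\Phi$ is an open immersion.

Finally, consider a point $(Q+_zB(\lambda),\,z^*)$ with $\phi(Q)\ne0$, and let $P\in V$ correspond to $Q$. Choose $P_1\in P+B(\lambda-\eps)$ with $f(P_1)=z^*$, and let $Q_1$ correspond to $P_1$. By (\ref{eq:balls}), $Q_1\in Q+_zB(\lambda-2\eps)$. Since $z(Q_1)\equiv z^*\equiv z(Q)$ modulo $v\ge\lambda$, we have $Q_1\in Q+_zB(\lambda)$. So the given point is $\Phi(P_1)$.
\end{proof}

\section{The case of small functions}

Let $(X,x)$ be a framed affinoid. For $f\in\cO(X)^n$, put $J(f):=\det(\partial f/\partial x)$. A \emph{gauge} is a finite tuple $u$ of elements of $\cO(X)$ containing $x$. Let $X_u$ be the subdomain $\{|u|\le1\}$. For a subtuple $y$ of length $n$, let $W_y\subset X_u$ be the rational subdomain where $|J(y)|$ is largest among all such subtuples. Then $y$ is a framing of $W_y$, and the $W_y$ cover $X_u$.

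An \emph{isometric ball of level $r$} at $P\in X_u(C)$ is a morphism $\sigma$ from the open polydisc $\{v(h)>r\}$ over $C$ to $X_u$ such that $\sigma(0)=P$ and
\[
v(u\sigma(h)-u\sigma(h'))=v(h-h').
\]
By the Cauchy estimates, the differential of $u\sigma$ is integral, and its reduction is constant of rank $n$. So the ball lies in each $W_y$ which it meets, and $y$ then maps it isomorphically onto an open polydisc of the same radius.

We call $P$ \emph{regular} if it has an isometric ball $\sigma$ of level $\delta/2$, and then call $\sigma(B(\delta))$ the \emph{disc} of $P$. The disc is the image of a section of some $y$, so it is the connected component of $P$ in $\{v(u-u(P))\ge\delta\}$. All its points are regular and have the same disc.

\begin{defn}
A function $\phi\in\cF(X)$ is \emph{small for $u$} if every $C$-point of its support is a regular point of $X_u$, on whose disc $\phi$ is constant.
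\end{defn}

Sums and products of functions small for $u$ are small for $u$. Order the subtuples, and let $W_y^\circ$ be $W_y$ minus the preceding subdomains. If $\phi$ is small, then $\phi1_{W_y^\circ}$ has level $\delta$ for $y$, and we put
\[
\tau(\phi):=\sum_y\tau_y(\phi1_{W_y^\circ}).
\]
For fixed $u$, this is additive in $\phi$.

\begin{lem}\label{lem:indep}
Let $X'\subset X$ be an affinoid open with any framing. If $\phi$ is small for a gauge $u$ on $X$ and for a gauge $u'$ on $X'$, then the two values of $\tau(\phi)$ agree.
\end{lem}

\begin{proof}
Let $P$ lie in the support. Its $u$-disc lies in the support, so $u'$ is power-bounded on it. Hence the concentric ball of level $2\delta$ lies in the $u'$-disc of $P$. The same holds with $u$ and $u'$ exchanged. So for subtuples $y$ of $u$ and $z$ of $u'$, the function $\phi1_{W_y^\circ\cap W_z^\circ}$ has level $2\delta$ for both $y$ and $z$. Now apply Proposition \ref{prop:two} on $W_y\cap W_z$.
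\end{proof}

A quasi-compact open $V\subset X_u$ is \emph{$e$-full for $u$} if every $P\in V(C)$ is $\sigma(0)$ for a morphism $\sigma\colon\BB_C\to V_C$ such that some maximal minor of $d(u\sigma)(0)$ has $v\le e$. This condition does not involve $x$. It persists when we append to $u$ functions which are power-bounded on $V$.

\begin{lem}\label{lem:full}
If $V$ is $e$-full for $u$, then each of its $C$-points has an isometric ball of level $2e$ contained in $V$. In particular, $1_V$ is small for $u$ when $e\le\delta/4$.
\end{lem}

\begin{proof}
Take $P$ and $\sigma$ as above, and $y$ with $P\in W_y$. The matrix $d(y\sigma)(0)$ is integral, and its inverse has $v\ge-e$. For $v(h)>2e$, Hensel's lemma gives an analytic solution $t=t(h)$ of $y\sigma(t)=y(P)+h$ with $v(t)\ge v(h)-e$. The nonlinear terms of $u\sigma(t)$ have $v\ge2v(t)>v(h)$, and $\partial u/\partial y$ is integral at $P$ by Cramer's rule. So $v(u\sigma(t)-u(P))\ge v(h)$. By the Cauchy estimates, $h\mapsto u\sigma(t(h))$ does not increase distances. It preserves them because $u$ contains $y$.
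\end{proof}

\section{The general case}

We keep $(X,x)$, and fix a tuple $\xi$ of power-bounded functions containing $x$ such that $L\langle\xi\rangle\to\cO(X)$ is surjective. Unless stated otherwise, gauges in this section contain $\xi$. We will extend $\tau$ to all of $\cF(X)$.

\begin{defn}
The \emph{depth} $A(w)\in[0,\infty]$ of $w\in X$ is the infimum of the real numbers $a$ such that
\[
v(J(f)(w))\ge\sum_iv(f_i(w))-a\qquad\text{for all }f\in\cO(X)^n.
\]
A quasi-compact open $V$ is \emph{$b$-thick} if every point of $V(C)$ is $\sigma(0)$ for a morphism $\sigma\colon\BB_C\to V_C$ with $v(\det d(x\sigma)(0))\le b$.
\end{defn}

The sets $\{A\le a\}$ are closed. Suppose that $A(w)<\infty$. Then the ideal of functions vanishing at $w$ is stable under the $\partial/\partial x_i$. Since $L$ is perfect, its zero locus is generically smooth, and so must be a connected component of $X$. For every $\eta>0$, scaling by constants gives $y\in\cO(X)^n$ with
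\begin{equation}\label{eq:extremal}
v(y(w))>0,\qquad A(w)-\eta<-v(J(y)(w))\le A(w).
\end{equation}

\begin{lem}\label{lem:thick}
If $A(w)<b$, then $w$ has a basis of $b$-thick neighborhoods.
\end{lem}

\begin{proof}
Take $y$ as in (\ref{eq:extremal}). By Cramer's rule, $\partial/\partial y_i$ lowers the valuation at $w$ by at most $\eta$. Let $W$ be an arbitrarily small rational neighborhood of $w$ on which $y$ is a framing and $-v(J(y))\le A(w)+\eta$. By continuity, the estimate of Lemma \ref{lem:estimate}(2) holds at $w$ for all $f\in\cO(W)$. So Lemma \ref{lem:thicken} gives a chart $w\in S\subset W$ of level $<3np\eta$. Its orbits show that $S$ is $(A(w)+\eta+3n^2p\eta)$-thick. It remains to take $\eta$ small.
\end{proof}

For a gauge $u$ and $a\in\QQ$, put
\[
A_u(P):=\max_y\big(-v(J(y)(P))\big),\qquad Y_u(a):=\{P\in X_u\mid A_u(P)\ge a\},
\]
where $y$ runs over the subtuples of length $n$. Here $Y_u(a)$ means the quasi-compact open with these $C$-points. We have $Y_u(0)=X_u$, and an $(a+e)$-thick subset of $Y_u(a)$ is $e$-full for $u$.

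Take $s\in\Gamma$ so large that $G:=B(s)$ acts on $(X,x)$. From now on, ``invariant'' refers to $G$. Since $A(\rho(w))\le ns$ for all $w$,
\begin{equation}\label{eq:stop}
\text{an invariant function vanishing on }\{A\le ns\}\text{ is zero.}
\end{equation}
We call a gauge $u$ \emph{stable} if, for $g\in G(C)$, each entry of $u(\,\cdot+g)$ is the sum of an $\cO_C$-linear combination of entries of $u$ and an element of $\cO_C\langle\xi\rangle$. In this case $G$ preserves $X_u$, the distance $v(u(P)-u(Q))$ and the function $A_u$. So it preserves regular points, discs and the sets $Y_u(a)$.

All sufficiently small functions come from $\cO_L\langle\xi\rangle$. Hence any finitely many gauges are stable, and any finitely many constructible functions are invariant, once $s$ is large. We always assume that $\xi$ is stable. For the same reason, if we append to a stable gauge a function and sufficiently many of its Taylor coefficients, the result is stable.

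The next two lemmas are the two halves of our induction on depth.

\begin{lem}\label{lem:peel}
Let $u_i$ be finitely many stable gauges, let $\phi_i$ be invariant functions supported in $Y_{u_i}(a)$, and let $e>0$. There are finitely many invariant quasi-compact opens $V_l$ and integers $c_{il}$ such that:
\begin{enumerate}
\item $\phi_i-\sum_lc_{il}1_{V_l}$ vanishes on $\{A\le a+e/2\}$;
\item if $c_{il}\ne0$, then $V_l$ is $e$-full for $u_i$;
\item if $\sum_i\phi_i=0$, then $\sum_ic_{il}=0$ for all $l$.
\end{enumerate}
The $V_l$ may be taken inside any invariant quasi-compact open containing all the supports.
\end{lem}

\begin{proof}
Put $Z:=\{A\le a+e/2\}$. Every invariant quasi-compact open $\Omega$ contains an invariant $(a+e)$-thick open $\Omega^\dagger$ with $\Omega^\dagger\cap Z=\Omega\cap Z$. Indeed, we cover $\Omega\cap Z$ by finitely many thick opens of $\Omega$ using Lemma \ref{lem:thick}, and saturate their union under $G$.

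Choose a finite family of invariant quasi-compact opens whose indicator functions span the $\phi_i$, and which includes the $Y_{u_i}(a)$ and the prescribed open. Consider an atom of the Boolean algebra they generate, on which some $\phi_i$ is nonzero. Write it as $\Omega\setminus\Omega_1$, where $\Omega$ is the intersection of the members containing it and $\Omega_1\subset\Omega$ is an invariant quasi-compact open. If $\phi_i$ takes the value $c\ne0$ on the atom, then $\Omega\subset Y_{u_i}(a)$. For each atom, we list $\Omega^\dagger$ and $\Omega_1^\dagger$ among the $V_l$, with coefficients $c$ and $-c$ for the index $i$.
\end{proof}

\begin{lem}\label{lem:regauge}
Let $\phi$ be invariant, small for a stable gauge $u$, and zero on $\{A\le a\}$. Then $\phi$ is a finite sum of invariant functions $\phi_j$, each of which is small for $u$, small for a stable gauge $u_j$, and supported in $Y_{u_j}(a)$.
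\end{lem}

\begin{proof}
Let $w_0\in\supp\phi$. We will construct a stable gauge $u'\supset u$ and an invariant quasi-compact open $\Omega\ni w_0$ such that $\Omega\subset Y_{u'}(a)$, all $C$-points of $\Omega$ are regular for $u'$, and $\phi1_\Omega$ is small for $u$. This suffices. Indeed, finitely many such $\Omega_j$ cover the support, and we put $\phi_j:=\phi1_{\Omega_j}\prod_{i<j}(1-1_{\Omega_i})$. This function is small for $u$. It is also small for $u_j$, because the $u_j$-disc of a point lies in its $u$-disc.

We first replace $w_0$ by a better point. Let $T$ be the set of points at which every invariant function small for $u$ takes the same value as at $w_0$. It is compact in the constructible topology, so the real seminorms which its points define on $\cO(X)$ form a compact set. Choose $w\in T$ whose seminorm is maximal for the pointwise order, and a subtuple $y$ of $u$ with $w\in W_y$. By Lemma \ref{lem:thicken}, the set $W_y\cap\supp\phi$ lies in a rational subdomain $S\subset W_y$ which is a chart of level $\delta$ for $y$. The orbits of the points of $S\cap\supp\phi$ are their discs.

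The maps $\rho$ of $(X,G)$ and of $(S,B(\delta))$ send $w$ to points of $T$, and do not decrease seminorms. So both fix the seminorm of $w$. That is, for both actions,
\begin{equation}\label{eq:fixed}
v(f_\nu(w))\ge v(f(w))\quad\text{for all Taylor coefficients }f_\nu\text{ of any }f.
\end{equation}
In particular $a<A(w)\le ns$. Choose $\eta>0$ with $(n+2)\eta\le\delta/4$ and $A(w)-(n+1)\eta\ge a$, and take $z\in\cO(X)^n$ satisfying (\ref{eq:extremal}).

We now define $u'$. Let $z_\nu\in\cO(S)^n$ be the Taylor coefficients of $z$ for $B(\delta)$. They tend to zero and $S$ is rational in $X$, so we can write
\[
z_\nu=g_\nu/q+e_\nu,\qquad g_\nu\in\cO(X)^n,\quad q\in\cO(X).
\]
Here $q$ is invertible on $S$, almost all $g_\nu$ are zero, and the $e_\nu$ are so small that $v(e_\nu)>0$ and $v(\partial e_\nu/\partial x)\ge0$. Scale $q$ and the $g_\nu$ so that $0<v(q(w))<\eta$. Then $v(g_\nu(w))>0$. Let $u'$ be a stable gauge obtained by appending to $u$ the functions $q$ and $g_\nu$ and enough of their Taylor coefficients for $G$. By (\ref{eq:fixed}), all appended functions have positive valuation at $w$.

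By Lemma \ref{lem:thick} and (\ref{eq:fixed}), $w$ has an $(A(w)+\eta)$-thick neighborhood $V\subset S$ on which $v(q)<\eta$ and $-v(J(z))>A(w)-\eta$, and on which all Taylor coefficients for $B(\delta)$ of $z$ and $u'$ are power-bounded. Put $V':=V+B(\delta)$. Then $u'$ and the $z_\nu$ are power-bounded on $V'$. The units $q$ and $J(y)$ have constant valuation on each orbit in $S$. So $v(q)<\eta$ on $V'$, and the translations of $S$ preserve $|dx_1\wedge\dots\wedge dx_n|$. In particular $V'$ is $(A(w)+\eta)$-thick.

Let $Q=Q_0+h$ with $Q_0\in V(C)$ and $h\in B(\delta)(C)$. The identity
\[
q\,dz_\nu=dg_\nu-(g_\nu/q)\,dq+q\,de_\nu
\]
shows that the entries of $q\,dz_\nu$ at $Q$ are integral combinations of those of $du'$. The same is then true for $q\,dz'$, where $z':=z(\,\cdot-h)$, since $z'$ is an integral combination of the $z_\nu$. Therefore
\[
A_{u'}(Q)\ge-v(J(z')(Q))-n\eta=-v(J(z)(Q_0))-n\eta>A(w)-(n+1)\eta.
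\]

Let $\Omega$ be the saturation of $V'$ under $G$. It lies in $Y_{u'}(a)$ and is $(n+2)\eta$-full for $u'$, so its points are regular for $u'$ by Lemma \ref{lem:full}. The set $V'\cap\supp\phi$ is a union of $u$-discs, and $G$ preserves $\phi$ and permutes discs. So $\phi1_\Omega$ is small for $u$. Since $w\in\Omega\cap T$, we have $w_0\in\Omega$.
\end{proof}

\begin{prop}\label{prop:affinoid}
\begin{enumerate}
\item Let $X'\subset X$ be a quasi-compact open and let $0<e\in\QQ$. Then $\cF(X')$ is generated by the $1_V$ such that $V\subset X'$ is $e$-full for some gauge on $X$.
\item There is a unique homomorphism $\mu_X\colon\cF(X)\to K_0(\Rig_{L^*})_n$ which agrees with $\tau$ on all small functions.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\phi\in\cF(X')$, and take $s$ so that $\phi$ and $X'$ are invariant. Suppose that $\phi$ vanishes on $\{A\le a\}$; this is true for $a=-1$. If $w\in\supp\phi$, then $a<A(\rho(w))<\infty$. Apply (\ref{eq:extremal}) at $\rho(w)$ with small $\eta$, and append $y$ and its Taylor coefficients to $\xi$. We get a stable gauge $u$ with $\rho(w)\in Y_u(a)$, and hence $w\in Y_u(a)$. So $\phi$ is a finite sum of invariant functions supported in sets $X'\cap Y_{u_i}(a)$. By Lemma \ref{lem:peel}, modulo the proposed generators, $\phi$ equals an invariant function on $X'$ vanishing on $\{A\le a+e/2\}$. By (\ref{eq:stop}), we reach zero after finitely many steps.

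(2) Take a rational $0<e\le\delta/4$. By (1) and Lemma \ref{lem:full}, small functions generate $\cF(X)$. It remains to show that if $\phi_i$ is small for $u_i$ and $\sum\phi_i=0$, then $\sum\tau(\phi_i)=0$. Fix $s$ so that the $\phi_i$ are invariant and the $u_i$ are stable. Suppose that each $\phi_i$ is supported in $Y_{u_i}(a)$; this is true for $a=0$. With the notation of Lemma \ref{lem:peel}, the function $\phi_i':=\phi_i-\sum_lc_{il}1_{V_l}$ is small for $u_i$. By Lemma \ref{lem:indep}, the value $\tau(1_{V_l})$ does not depend on $i$. Hence
\[
\sum_i\phi_i'=0,\qquad\sum_i\tau(\phi_i')=\sum_i\tau(\phi_i).
\]
If $a+e/2\ge ns$, then every $\phi_i'$ is zero by (\ref{eq:stop}). Otherwise we decompose each $\phi_i'$ by Lemma \ref{lem:regauge}. This gives a relation of the original kind, with the same $s$ and the same sum of values of $\tau$, and with $a+e/2$ in place of $a$. So the process ends after finitely many steps.
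\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Every variety is covered by framed affinoids. So by Proposition \ref{prop:affinoid}(1), the $e$-full sets $V$ generate $K_0(\Rig_L)_n$, and hence so do the sets $V\cap W_{y_1}\cap\dots\cap W_{y_j}$ with $j\ge1$. By Lemmas \ref{lem:full} and \ref{lem:thicken}, the latter are charts of any level $>2e$. This proves (1).

Let $X'\subset X$ be an affinoid open with any framing and any tuple $\xi'$ as above. If $V\subset X'$ is $e$-full for a gauge $u$ on $X$, then it is $e$-full for the gauge $(\xi',u)$ on $X'$. By Proposition \ref{prop:affinoid}(1) and Lemma \ref{lem:indep}, $\mu_X$ restricts to $\mu_{X'}$. In particular $\mu_X$ is independent of $x$ and $\xi$. By inclusion-exclusion, these maps define a homomorphism $\mu$ on $K_0(\Rig_L)_n$.

Finally, let $(U,x)$ be a chart of level $<r_n:=\delta/(4n)$. To show $\mu[U]=[U^*]$, we may assume that $U$ is affinoid by Lemma \ref{lem:cover}. Then $U$ is $\delta/4$-full both for $\xi$ and for the gauge consisting of $x$ alone. Lemma \ref{lem:indep} gives $\mu[U]=\tau_x(1_U)=[U^*]$.
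\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Specialization}

We now prove Theorem \ref{thm:spec}, and suppose Assumption \ref{assu} from here on. Let $K$ be the completion of $F(\pi^{1/p^\infty})$. It is perfectoid, and $K^\flat$ is the completion of $\bigcup_mk((t_m))$, where $t^\sharp=\pi$ and $t_m:=t^{1/p^m}$.

Following Nicaise and Ottem \cite{NO}, let $R_n$ be the Grothendieck group of $k$-varieties of dimension $\le n$. It maps to $K_0(\Var_k)$. Taking $n$-dimensional components, it also maps to the free abelian group on birational types. We lift $\psi$ and $\psi_{\bir}$ simultaneously by attaching to an $n$-dimensional snc divisor $D$ the element
\[
\Psi(D):=\sum_H(-1)^{|H|-1}[D_H^\circ\times\GG_m^{|H|-1}]\in R_n.
\]
For an abelian group $R$, let $R^\infty$ be the group of sequences in $R$ modulo those which are eventually zero. It contains $R$ as the constant sequences.

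A \emph{model over $k[t_m]$} is a flat separated $k[t_m]$-scheme of finite type which is smooth of relative dimension $n$ over $t_m\ne0$. Its \emph{rigid fiber} is the generic fiber of its $t_m$-adic completion. The following is the usual construction of the motivic volume.

\begin{lem}\label{lem:vol}
There is a homomorphism $\Vol\colon K_0(\Rig_{K^\flat})_n\to R_n^\infty$ with the following property. Let $Y$ be the base change to $K^\flat$ of the rigid fiber of a model $\cY$. Then, for large $m$, the $m$th term of $\Vol(Y)$ is $\Psi$ of the reduced special fiber of a desingularization of $\cY\otimes k[t_m]$.
\end{lem}

\begin{proof}
Fix $m$ and a model $\cY$ over $k[t_m]$. We apply Assumption \ref{assu} with $U=\{t_m\ne0\}$. Consider a blowup as in part (2), whose center $Z$ has codimension $c$ and lies in $q\ge1$ components of the divisor. Over $Z\cap D_H^\circ$, it is a $\PP^{c-1}$-bundle in which these components cut out coordinate hyperplanes. So the invariance of $\Psi$ reduces to the identity
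\[
\sum_{j=0}^{q-1}\binom qj(1-\LL)^j(\LL-1)^{q-j-1}\LL^{c-q}+(1-\LL)^q[\PP^{c-q-1}]=(1-\LL)^{q-1}.
\]
We thus get an invariant of $\cY$.

This invariant depends only on the rigid fiber. Indeed, by Raynaud's theorem \cite{BL}, two models with isomorphic rigid fibers have isomorphic completions after blowups centered in their special fibers. The center of a desingularization of one can then be transported to the other, where it gives a desingularization with the same special fiber. Also, finitely many quasi-compact opens of the rigid fiber come from open subschemes of one blowup of $\cY$. So the invariant is additive.

Now let $X$ be a framed affinoid over $K^\flat$. In a presentation as in Lemma \ref{lem:thicken}, Hensel's lemma allows us to replace the equations by nearby polynomials over some $k[t_m]$. So $X$ comes from a model, and its quasi-compact opens descend for large $m$. Letting $m$ vary, we get an additive function of these opens with values in $R_n^\infty$.

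Let $i\colon X'\to X$ be an open immersion of framed affinoids, each with a chosen descent. By Hensel's lemma, $i$ is approximated by morphisms defined over $k((t_m))$ for large $m$. A close approximation differs from $i$ by an automorphism of $i(X')$ close to the identity. So the descents of $X'$ and $i(X')$ are isomorphic for large $m$. Our functions are therefore compatible and independent of the descents, and inclusion-exclusion defines $\Vol$.
\end{proof}

If $P$ is a smooth $k$-variety and $\tilde P$ is the rigid fiber of $P\otimes_kk[t]$, base changed to $K^\flat$, the construction gives
\begin{equation}\label{eq:product}
\Vol(Y\times\tilde P)=\Vol(Y)\cdot[P].
\end{equation}
For a rigid variety $X$ over $K$, we put $\Vol(X):=\Vol(\mu[X])$.

\begin{lem}\label{lem:semistable}
Let $\cX$ be a separated strictly semistable $\cO$-scheme of finite type, and let $X$ be its rigid fiber, base changed to $K$. Then $\Vol(X)=\Psi(\cX_k)$. If $\cX$ is smooth with special fiber $P$, then $\mu[X]=[\tilde P]$.
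\end{lem}

\begin{proof}
By additivity, we may assume that $\cX$ is affine and \'etale over $\cM_j$. Let $\cM_j'$ be defined by $x_0\cdots x_j=t$ over $k[t]$. Choose an \'etale morphism $\cX'\to\cM_j'$ with the same special fiber as $\cX\to\cM_j$, and let $X'$ be the associated rigid variety over $K^\flat$.

We claim that $\mu[X]=[X']$. Let $N$ be a large power of $p$, and cover $X$ by the pieces
\[
\frac{a_i}Nv(\pi)\le v(x_i)\le\frac{a_i+1}Nv(\pi)\qquad(1\le i\le j),
\]
where $0\le a_i<N$. We frame such a piece by $x_i/\pi^{a_i/N}$ for $1\le i\le j$ and $x_i$ for $i>j$. Translation by $B(2v(\pi)/N)$ changes $x_0,\dots,x_n$ by topologically nilpotent elements, so it lifts along $\cX\to\cM_j$. Thus the pieces and their intersections are charts of this level. The map $\sharp$ is multiplicative, so it takes points of $\cM_j'$ to points of $\cM_j$. Lifts of points along an \'etale morphism are determined modulo $t$ and $\pi$ respectively, where the two \'etale morphisms coincide. Hence the tilt of each of our charts is the corresponding piece of $X'$. The claim follows from Proposition \ref{prop:main}. The case $j=0$ gives the last assertion of the lemma.

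To compute $\Vol(X')$, we pull back to $\cX'\otimes k[t_m]$ a projective toric resolution of $x_0\cdots x_j=t_m^{p^m}$. The strata over $D_H^\circ$ are the varieties $D_H^\circ\times\GG_m^{|H|-\dim\sigma}$, where $\sigma$ runs over the cones subdividing the interior of the face corresponding to $H$. Such a stratum lies on $\dim\sigma$ components. Since $\sum_\sigma(-1)^{\dim\sigma}=(-1)^{|H|}$, we obtain $\Psi(\cX_k)$ for every $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $X$ be a rigid variety over $K$, and let $\tilde X\to X$ be the blowup along a smooth center $Z$ of codimension $c\ge1$, with exceptional divisor $E$. Locally on $X$, the center has a neighborhood isomorphic to the product of $Z$ and the $c$-dimensional unit polydisc \cite[Th.\ 1.18]{Kie}. This polydisc and its blowup at the origin have smooth models, with special fibers $\Aff^c$ and $\mathrm{Bl}_0\Aff^c$. From additivity, the multiplicativity of $\mu$, Lemma \ref{lem:semistable} and (\ref{eq:product}), we get
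\[
\Vol(\tilde X)-\Vol(X)=\Vol(Z)\cdot([\PP^{c-1}]-1),\qquad\Vol(E)=\Vol(Z)\cdot[\PP^{c-1}].
\]

We apply this to the analytifications over $K$ of smooth proper $F$-varieties. By Bittner's theorem \cite{Bit}, $K_0(\Var_F)$ is presented by these varieties and the relations $[\tilde X]-[E]=[X]-[Z]$. So $\Vol$ induces a homomorphism $K_0(\Var_F)\to K_0(\Var_k)^\infty$. By Lemma \ref{lem:semistable}, it sends $[\cX_F]$ to the constant sequence $\psi(\cX)$. This proves the first assertion.

The difference $\Vol(\tilde X)-\Vol(X)$ is represented by varieties of dimension $<n$. By weak factorization in characteristic zero \cite{AKMW}, the sequence of birational classes obtained from $\Vol(X)$ is therefore a birational invariant of smooth proper $F$-varieties. For $\cX_F$ it is the constant sequence $\psi_{\bir}(\cX)$, which proves the second assertion.
\end{proof}

\section{Closing comments}

Assumption \ref{assu} enters only through Lemma \ref{lem:vol}, and only in dimension $n+1$. Any other construction of such a volume in characteristic $p$ would serve equally well.

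We do not know whether the sequence $\Vol(X)$ is always eventually constant. If it is, we get a motivic volume $K_0(\Var_F)\to K_0(\Var_k)$ defined also on varieties without a semistable model.

Our method begins with an infinitely ramified extension of $F$. It therefore says nothing directly about the Serre invariant or Yasuda's refinement, which depend on the multiplicities of the special fiber. A version of Theorem \ref{thm:main} for discretely valued fields would be needed for this purpose.

\end{document}
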